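\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}

\title{Handles, entropy, and the stable range for finite group actions on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a cover of a surface of genus $g$ with finite deck group $G\neq 1$ is trivial over some handle as soon as $g\geq 2900\log_2|G|$. We deduce that the orientation preserving actions of $G$ on closed surfaces with quotient genus at least $6000\log_2|G|$ are classified by their branch data and Schur invariants. Both bounds are optimal up to the constants. It also follows that the Putman--Wieland conjecture holds, and that the Prym representation is arithmetic, for all Galois covers of degree at most $2^{g/3000}$.
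\end{abstract}

\maketitle

\section{Introduction}

Nielsen \cite{Ni} classified the actions of finite cyclic groups on closed oriented surfaces by their branch data. Edmonds \cite{Ed} treated abelian groups $G$, for which a class in $H_2(G;\Z)$ is needed as well. These invariants are not complete for a general finite group, but Livingston \cite{Li1} proved that two free actions with the same class become equivalent after trivial handles are added to the quotient surfaces. Dunfield and Thurston \cite{DT} observed that a quotient of genus $g>|G|$ always contains a trivial handle. They concluded that $H_2(G;\Z)$ classifies free actions for all sufficiently large $g$, and Catanese, L\"onne, and Perroni \cite{CLP} extended this to actions with branch points. The conclusion rests on the fact that a non-increasing sequence of positive integers is eventually constant, so it leaves open where the stable range begins. For general $G$, the explicit ranges known to us, such as those in the homological stability theorem of Putman \cite{Pu2}, are linear in $|G|$. A similar barrier appears in the conjecture of Putman and Wieland \cite{PW} on the homology of finite covers, which Landesman and Litt \cite{LL1} proved for $|G|<g^2$.

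Endo, Hasegawa, Kamada, and Tanaka \cite{EHKT} obtained a stable classification of Lefschetz fibrations by means of charts, which are labeled graphs recording a monodromy (see Kamada \cite{Ka}). Their main device is a `universal' piece with two properties. Its boundary monodromy is trivial, so it can be carried across any edge. Its labels generate the whole group, so the conjugations picked up on the way can be undone. Once enough such pieces have been added, the classification reduces to a count.

In this paper we consider the analogous stable classification for finite monodromy groups and determine the order of growth of the stable range. The new point is that nothing has to be added: a surface of genus at least $2900\log_2|G|$ already contains a trivial handle, which plays a similar role. As a result, the actions of $G$ with quotient genus at least $6000\log_2|G|$ are classified by their branch data and Schur invariants, whatever the number of branch points. In Section 2 we prove a sliding lemma and recall the stable classification. In Section 3 we find a trivial handle by an entropy argument. Section 4 contains the classification theorem, together with groups for which it fails in a genus greater than $\frac18\log_2|G|$. In Section 5 we prove the Putman--Wieland conjecture for $|G|\leq 2^{g/3000}$, give an exponential lower bound in a problem of Livingston \cite{Li2}, and list some questions.

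\section{Finite covers and their stabilizations}

This section fixes terminology and recalls what is known after stabilization. Throughout the paper $G$ is a non-trivial finite group and
\[
\ell:=\log_2|G|\geq 1 .
\]
Surfaces are compact, connected, and oriented, and diffeomorphisms preserve orientations.

\subsection{Covers and trivial handles}

Let $B$ be a surface and $P$ a finite subset of its interior.

\begin{defn}
A {\it $G$--cover} $\xi$ of $(B,P)$ is a principal $G$--bundle over $B-P$. Its {\it genus} is the genus of $B$. It is {\it connected} if its total space is connected, that is, if its monodromy $\pi_1(B-P)\to G$ is onto. Two $G$--covers are {\it equivalent}, written $\xi\cong\xi'$, if some diffeomorphism $(B,P)\to(B',P')$ is covered by an isomorphism of $G$--bundles.
\end{defn}

If $B$ is closed and $\xi$ is connected, the total space completes to a closed surface $\tilde B$ on which $G$ acts with quotient $B$. Classifying faithful $G$--actions up to equivariant diffeomorphism is the same as classifying connected covers with non-trivial monodromy around each point of $P$.

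\begin{defn}
A {\it handle} is a subsurface $T\subset\operatorname{Int}B-P$ of genus one with one boundary component. It is {\it trivial} if $\xi$ is trivial over $T$. In this case we write $\xi/T$ for the cover obtained by replacing $T$ with a disk. Conversely, the {\it stabilization} $s\xi$ is obtained by replacing a disk in $\operatorname{Int}B-P$ with a trivial handle.
\end{defn}

Any two disks in $\operatorname{Int}B-P$ are isotopic, so $s\xi$ is well defined up to equivalence, and $\xi\cong s(\xi/T)$. Neither operation changes the image of the monodromy.

Let $x\subset\operatorname{Int}B-P$ be a non-separating simple closed curve with trivial monodromy. Cut $B$ along $x$ and attach two disks $D_1,D_2$. The result is a surface $B_x$ with a $G$--cover $\xi_x$.

\begin{lem}\label{slide}
If $\xi_x$ is connected, then $x$ lies in a trivial handle $T$ with $\xi/T\cong\xi_x$.
\end{lem}

\begin{proof}
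Let $p_i$ be the center of $D_i$. Every path from $p_1$ to $p_2$ in $B_x-P$ is homotopic, relative to its ends, to an embedded arc. Indeed, put the path in general position and consider the double point which it visits last. Push the earlier strand through this point along the final segment of the path and over $p_2$. This removes one double point and creates none, so we may continue by induction. After an isotopy, the arc meets $D_1$ and $D_2$ in radii ending at the same point of $x$. It then closes up to a simple closed curve $y\subset B-P$ which meets $x$ once.

Choose a lift $\tilde x$ of $x$, and let $\tilde D_1,\tilde D_2$ be the lifts of $D_1,D_2$ attached to its two sides. Since $\xi_x$ is connected, there is a path from the center of $\tilde D_1$ to the center of $\tilde D_2$. Apply the construction above to its projection. The resulting curve $y$ has a closed lift, hence trivial monodromy. A regular neighborhood of $x\cup y$ is the required handle.
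\end{proof}

\begin{rem}
This resembles the mechanism of \cite[Section 4]{EHKT}; compare also \cite[Section 6]{DT}. If $\xi_x$ is drawn as a chart, the foot $D_2$ of the tube can be carried across any edge, at the price of a hoop around the tube. Since the monodromy of $\xi_x$ is onto, a suitable route cancels all the hoops. Thus $x$ supplies the mobility of a universal piece, and the rest of the surface supplies its labels.
\end{rem}

\subsection{The Schur invariant}

In this subsection $B$ is closed. The {\it branch data} of a cover are the distinct conjugacy classes $C_1,\dots,C_m$ which occur as monodromies around points of $P$, together with their multiplicities $n_1,\dots,n_m\geq1$. We allow $m=0$.

Fix branch data and elements $t_j\in C_j$. Let $K$ be a $K(G,1)$, and form $K^+$ by attaching a $2$--cell along a loop representing $t_j$ for each $j$. There is an exact sequence
\[
0\to H_2(G;\Z)\to H_2(K^+;\Z)\to\Z^m\to G/[G,G].
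\]
An element $z$ commuting with $t_j$ defines a torus $(t_j,z)$ in $K$. Let $\Theta\subset H_2(G;\Z)$ be the subgroup generated by the classes of all these tori, and let
\[
\mathcal S\subset H_2(K^+;\Z)/\Theta
\]
be the preimage of $(n_1,\dots,n_m)$. If $t_1^{n_1}\cdots t_m^{n_m}\in[G,G]$, then $\mathcal S$ is a coset of $H_2(G;\Z)/\Theta$. Otherwise it is empty.

Let $\xi$ have the given branch data, and let $B^\circ$ be the complement of small open disks around $P$. Choose a classifying map $B^\circ\to K$ which sends the boundary of each disk to the appropriate loop $t_j$. Extend it to $B\to K^+$ by the characteristic maps of the cells. Two such classifying maps are freely homotopic, and a homotopy traces out a torus $(t_j,z)$ on each boundary circle. Conversely, any such tori can be inserted in collars of the boundary circles. Hence the possible images of $[B]$ form exactly one coset of $\Theta$.

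\begin{defn}
This coset $\sigma(\xi)\in\mathcal S$ is the {\it Schur invariant} of $\xi$.
\end{defn}

It is preserved by equivalence and by stabilization. When $P$ is empty, it is the image of $[B]$ in $\mathcal S=H_2(G;\Z)$. The next theorem is known, and we include its proof for completeness.

\begin{thm}[Livingston \cite{Li1}; see also \cite{DT,CLP}]\label{stable}
Fix branch data.
\begin{enumerate}
\item Every element of $\mathcal S$ is the Schur invariant of a connected cover of some genus.
\item If $\xi$ and $\xi'$ are connected covers of the same genus and $\sigma(\xi)=\sigma(\xi')$, then $s^N\xi\cong s^N\xi'$ for some $N\geq0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Writing $\prod t_j^{n_j}$ as a product of commutators gives a cover with the given branch data. Every class in $H_2(G;\Z)$ is represented by a map of a closed surface to $K$, so a connected sum adjusts the invariant at will. Connected sums with the null-homologous tori $(z,1)$, $z\in G$, then make the cover connected.

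(2) Choose the classifying maps so that $B$ and $B'$ have the same class in $H_2(K^+;\Z)$. Glue $B^\circ$ to $-B'^\circ$ along boundary circles of the same type. Since $H_2(G;\Z)$ injects into $H_2(K^+;\Z)$, the result is null-homologous in $K$. Oriented bordism agrees with homology in degree two, so it bounds a connected oriented $3$--manifold $M$ mapping to $K$.

View $M$ as a cobordism from $B^\circ$ to $B'^\circ$ which is a product along the boundary. Decompose it into $1$--handles followed by $2$--handles. The middle level is obtained from $B^\circ$ by attaching $N$ tubes whose belt circles have trivial monodromy. By $N$ applications of Lemma \ref{slide}, its cover is equivalent to $s^N\xi$. Seen from the other end, it is equivalent to $s^N\xi'$.
\end{proof}

\section{Existence of trivial handles}

Here we attach a probability measure on $G$ to each monodromy and use its entropy to locate a trivial handle.

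\subsection{Labels of simple arcs}

Take the rectangle $[0,k]\times[0,1]$, and attach two interlocked bands to the top of each of its $k$ unit squares. The result $\Sigma_k$ has genus $k$ and one boundary component. Let $T_i$ be the $i$-th square with its bands. A {\it block} is a union of consecutive $T_i$. We use the bottom side $J$ of the rectangle in place of a base point, and write $\mathcal M_k$ for the mapping class group of $\Sigma_k$ relative to the boundary.

\begin{defn}
A properly embedded oriented arc in $\Sigma_k$ is {\it admissible} if it is non-separating, both of its ends lie in $J$, and it starts to the left of where it ends. We use the same word for its class in $\pi_1(\Sigma_k,J)$.
\end{defn}

Let $a_i,b_i$ be the admissible arcs in $T_i$ which run once over the first and the second band, respectively. They form a free basis of $\pi_1(\Sigma_k,J)$. We need three elementary facts.
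\begin{itemize}
\item[(A1)] $\mathcal M_k$ acts transitively on the admissible classes.
\item[(A2)] For each block $T_{p+1}\cup\dots\cup T_{p+j}$, some element of $\mathcal M_k$ takes $a_i,b_i$ to $a_{p+i},b_{p+i}$ for all $i\leq j$.
\item[(A3)] If $x_1,\dots,x_r$ $(r\geq1)$ are admissible arcs in non-overlapping blocks, ordered from left to right, then $x_1\cdots x_r$ is admissible.
\end{itemize}
For (A1) and (A2), cut along the arcs in question and apply the classification of surfaces. For (A3), join the arcs along $J$ and push the joins into the interior. The resulting arc is embedded, and it is non-separating because its homology class is non-zero.

A {\it monodromy} on $\Sigma_k$ is a homomorphism $\varphi\colon\pi_1(\Sigma_k,J)\to G$, and $\varphi(x)$ is the {\it label} of $x$. The orbit $O(\varphi)$ of $\varphi$ under $\mathcal M_k$ is finite. In the rest of this section, $\psi$ denotes a uniformly random element of $O(\varphi)$.

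\begin{defn}
We denote the law of $\psi(a_1)$ by $\mu_\varphi$.
\end{defn}

The measure $\mu_\varphi$ depends only on $O(\varphi)$. By (A1), $\psi(x)$ has law $\mu_\varphi$ for every admissible $x$, and $\supp\mu_\varphi$ is the set of labels of admissible arcs under $\varphi$.

The mapping class group of a block acts on $O(\varphi)$ without changing the labels of the $a_i,b_i$ outside the block. This gives the following principle.
\begin{itemize}
\item[(U)] Given the labels outside a block and the orbit of the restriction of $\psi$ to the block, this restriction is uniformly distributed on its orbit.
\end{itemize}

The proof of the next lemma uses the random subproducts of \cite{BCFLS}.

\begin{lem}\label{escape}
If a subgroup $H\subset G$ does not contain the image of $\varphi$, then $\mu_\varphi(G-H)\geq1/4$.
\end{lem}

\begin{proof}
Let $A$ be a uniformly random subset of $\{1,\dots,k\}$, independent of $\psi$. Put $a_A=\prod_{i\in A}a_i$ and $b_A=\prod_{i\in A}b_i$, with the factors in increasing order. By (A3) these are admissible unless $A$ is empty, in which case they are trivial. Hence
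\[
\Pr(\psi(a_A)\notin H)+\Pr(\psi(b_A)\notin H)\leq2\mu_\varphi(G-H).
\]

Now fix $\psi$. It has the same image as $\varphi$, so one of the lists $(\psi(a_i))$ and $(\psi(b_i))$ has an entry outside $H$. Call this list $(z_i)$, and let $z_j$ be its last such entry. Once $A-\{j\}$ is fixed, the product $\prod_{i\in A}z_i$ equals $uh$ or $uz_jh$ with equal probability, for some $u\in G$ and $h\in H$. These two elements cannot both lie in $H$. So the left side of the inequality is at least $1/2$.
\end{proof}

Let $\psi_j$ be the restriction of $\psi$ to $\Sigma_j=T_1\cup\dots\cup T_j$, and let $H_j$ be its image, with $H_0=1$. Put $q_j=\Pr(H_j\neq G)$.

\begin{lem}\label{generate}
If $\varphi$ is surjective, then $q_0+q_1+\dots+q_k\leq4\ell$. Consequently, the restriction of $\psi$ to a given block of genus $j$ fails to be surjective with probability at most $4\ell/j$.
\end{lem}

\begin{proof}
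Let $j<k$. Condition on $\psi_j$ and on the orbit of the restriction of $\psi$ to $T_{j+1}\cup\dots\cup T_k$. If $H_j\neq G$, the image of this restriction is not contained in $H_j$. By (U) and Lemma \ref{escape}, we then have $\psi(a_{j+1})\notin H_j$ with probability at least $1/4$. Therefore
\[
\ell=\sum_{j=0}^{k-1}\E\log_2[H_{j+1}:H_j]\geq\frac14\sum_{j=0}^{k-1}q_j .
\]
As $q_k=0$, this is the first assertion. The sequence $q_j$ is non-increasing, so $q_j\leq4\ell/j$, and (A2) transfers this bound to every block of genus $j$.
\end{proof}

\subsection{A destabilization theorem}

The goal of this subsection is the first of our two main results.

\begin{thm}\label{main1}
Every $G$--cover of genus $g\geq2900\log_2|G|$ has a trivial handle.
\end{thm}

\begin{rem}
Dunfield and Thurston \cite[Section 6]{DT} obtain a trivial handle for $g>|G|$ from the pigeonhole principle. The logarithm cannot be improved. For $G=H_1(B;\Z/2)$, which has order $2^{2g}$ when $B$ is closed, the tautological cover has non-trivial monodromy on every non-separating simple closed curve.
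\end{rem}

For probability measures $\mu,\nu$ on $G$ we write
\begin{gather*}
\|\nu-\mu\|=\max_{S\subset G}|\nu(S)-\mu(S)|,\qquad
h(\mu)=-\sum_z\mu(z)\ln\mu(z),\\
D(\nu\,|\,\mu)=\sum_z\nu(z)\ln\frac{\nu(z)}{\mu(z)} .
\end{gather*}
We use the bounds $0\leq h(\mu)\leq\ln|G|$ and Pinsker's inequality $2\|\nu-\mu\|^2\leq D(\nu\,|\,\mu)$; see \cite{CT}. The right translate of $\mu$ by $z\in G$ is denoted by $\mu z$.

The following lemma is a variant of a standard fact on almost invariant sets; compare Fournier \cite{Fo}.

\begin{lem}\label{gap}
Let $\mu$ be a probability measure on $G$, and put $d(z)=\|\mu z-\mu\|$. If $\sum_z\mu(z)d(z)<1/32$, then $H=\{z\mid d(z)\leq1/4\}$ is a subgroup and $\mu(H)>3/4$.
\end{lem}

\begin{proof}
We have $d(z^{-1})=d(z)$ and $d(zz')\leq d(z)+d(z')$. By Markov's inequality, the set $S=\{z\mid d(z)\leq1/8\}$ satisfies $\mu(S)>3/4$. Suppose that $d(z)\leq1/2$. Then
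\[
\mu(Sz^{-1})=(\mu z)(S)\geq\mu(S)-d(z)>1/4,
\]
so $Sz^{-1}$ meets $S$. Thus $z\in S^{-1}S$, and hence $d(z)\leq1/4$. This applies to any product $z$ of two elements of $H$, so $H$ is a subgroup. It contains $S$.
\end{proof}

For a monodromy $\varphi$ on $\Sigma_k$ with $k\geq2$, we set
\[
\Delta(\varphi)=h(\mu_\varphi)-\E\,h(\mu_{\psi_{k-1}}).
\]
It is familiar from the theory of random walks that a small entropy increment forces almost invariance \cite{KV}. What is special here is that $a_1$, $a_k$, and their product $a_1a_k$ all lie in one orbit of $\mathcal M_k$.

\begin{lem}\label{entropy}
We always have $\Delta(\varphi)\geq0$. If $\varphi$ is surjective and $|\supp\mu_\varphi|\leq|G|/2$, then $\Delta(\varphi)\geq1/2048$.
\end{lem}

\begin{proof}
Put $\mu=\mu_\varphi$, $\nu=\mu_{\psi_{k-1}}$, and $X=\psi(a_k)$. Thus $\nu$ is a random measure, and $X$ is a random element with law $\mu$. Condition on $X$, on $\psi(b_k)$, and on the orbit of $\psi_{k-1}$. By (U), the conditional law of $\psi(a_1)$ is $\nu$, and that of $\psi(a_1a_k)$ is $\nu X$. Both $a_1$ and $a_1a_k$ are admissible, so
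\[
\E\,\nu=\mu=\E\,(\nu X).
\]
Since $h(\nu X)=h(\nu)$, it follows that
\[
\E\,D(\nu\,|\,\mu)=\E\,D(\nu X\,|\,\mu)=h(\mu)-\E\,h(\nu)=\Delta(\varphi).
\]
In particular $\Delta(\varphi)\geq0$. With $d$ as in Lemma \ref{gap}, we have
\[
d(X)\leq\|\mu X-\nu X\|+\|\nu X-\mu\|=\|\nu-\mu\|+\|\nu X-\mu\| .
\]
The inequalities of Pinsker and Jensen now give
\[
\sum_z\mu(z)d(z)=\E\,d(X)\leq\sqrt{2\Delta(\varphi)} .
\]

Suppose that $\varphi$ is surjective and $\Delta(\varphi)<1/2048$. Then Lemma \ref{gap} applies, and the subgroup $H$ which it provides equals $G$ by Lemma \ref{escape}. So $d(z)\leq1/4$ for all $z\in G$. The average of the translates $\mu z$ over $z\in G$ is the uniform measure, which is therefore within $1/4$ of $\mu$. Hence $|\supp\mu|\geq3|G|/4$.
\end{proof}

\begin{prop}\label{half}
If $\varphi$ is a surjective monodromy on $\Sigma_k$ and $k\geq1424\,\ell$, then more than half of the elements of $G$ are labels of admissible arcs.
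\end{prop}

\begin{proof}
Suppose that $|\supp\mu_\varphi|\leq|G|/2$. An admissible arc of $\Sigma_j$ is admissible in $\Sigma_k$, so $\supp\mu_{\psi_j}\subset\supp\mu_\varphi$ for every $\psi$ and every $j\geq1$. Put $e_j=\E\,h(\mu_{\psi_j})$. By (U), the restriction $\psi_j$ is uniform on its orbit once this orbit is given. Together with Lemma \ref{entropy}, this yields
\[
e_j-e_{j-1}=\E\,\Delta(\psi_j)\geq\frac{1-q_j}{2048}\qquad(2\leq j\leq k).
\]
We sum over $j$, using Lemma \ref{generate} and $q_0=1$, and obtain
\[
\ell\ln2\geq e_k-e_1\geq\frac{k-4\ell}{2048}.
\]
Thus $k\leq(4+2048\ln2)\,\ell<1424\,\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Restrict the cover to a copy of $\Sigma_g$ in $\operatorname{Int}B-P$, and let $\varphi$ be its monodromy. If $\varphi$ is trivial, we are done. Otherwise we replace $G$ by the image of $\varphi$, which does not increase $\ell$, and so assume that $\varphi$ is surjective.

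Put $k=\lceil1424\,\ell\rceil$ and $r=\lceil5\ell\rceil$. Since $2k+r\leq2856\,\ell\leq g$, there are three consecutive blocks of genera $k$, $k$, and $r$. By Lemma \ref{generate}, the probability that $\psi$ fails to be surjective on one of them is at most $8/1424+4/5<1$. After applying a diffeomorphism, we may therefore assume that $\varphi$ is surjective on each of the three blocks.

Let $A_1$ and $A_2$ be the sets of labels of admissible arcs in the first and the second block. By Proposition \ref{half}, each has more than $|G|/2$ elements, so $A_1$ meets $A_2^{-1}$. Hence there are admissible arcs $x_1$ and $x_2$ in these blocks with $\varphi(x_1x_2)=1$. By (A3), the class $x_1x_2$ is represented by a non-separating simple closed curve $x$ in the interior of the union of the first two blocks.

The curve $x$ has trivial monodromy. Its complement contains the third block, so the cover obtained by cutting along $x$ is connected. Lemma \ref{slide} now provides a trivial handle.
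\end{proof}

\section{The classification theorem}

We now remove the stabilizations from Theorem \ref{stable}. All base surfaces in this section are closed. Our second main result reads as follows.

\begin{thm}\label{main2}
Let $g\geq6000\log_2|G|$, and fix any branch data. Then the Schur invariant is a bijection from the set of equivalence classes of connected $G$--covers of genus $g$ with these branch data onto $\mathcal S$. In particular, the free actions of $G$ with quotient genus $g$ are classified by $H_2(G;\Z)$.
\end{thm}

\begin{rem}
With an unspecified lower bound on $g$, this is the theorem of Dunfield and Thurston \cite{DT} in the free case and of Catanese, L\"onne, and Perroni \cite{CLP} in general.
\end{rem}

Put $\kappa=\lceil2900\,\ell\rceil$. We first show that trivial handles can be cancelled. The method of checking such a statement on generators of the mapping class group is that of Putman \cite{Pu1}.

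\begin{prop}\label{cancel}
If $\xi$ and $\xi'$ have genus $g\geq2\kappa$ and $s\xi\cong s\xi'$, then $\xi\cong\xi'$.
\end{prop}

\begin{proof}
Let $(B,P)$ be the base of $s\xi$, which has genus $g+1$. Draw its handles in a row, with $P$ at the right end. Let $R\subset R^+$ be the subsurfaces with one boundary component which consist of the first $\kappa$ and the first $\kappa+1$ handles. The mapping class group of $(B,P)$ is generated by the standard Dehn twists and half twists \cite[Section 4.4]{FM}. Each of them involves at most two adjacent handles, or only the last handle and $P$. So each is supported in $R^+$ or in $B-R$.

The complement of $R^+$ has genus $g-\kappa\geq\kappa$. It therefore contains a subsurface $L$ of genus $\kappa$ which has one boundary component and misses $P$. Every generator is the identity on $L$ or on $R$.

Let $\eta$ be any $G$--cover of $(B,P)$. By Theorem \ref{main1}, both $L$ and $R$ contain trivial handles of $\eta$. If $T\subset L$ and $T'\subset R$ are any two of these, then they are disjoint, and so
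\[
\eta/T\cong s\bigl((\eta/T)/T'\bigr)\cong\eta/T' .
\]
Hence all trivial handles contained in $L$ or in $R$ give one and the same equivalence class of covers of genus $g$. We denote it by $c(\eta)$.

Let $f$ be one of the generators. It is the identity on a trivial handle $T$ of $\eta$ lying in $L$ or in $R$, and so it induces an equivalence $(f^*\eta)/T\cong\eta/T$. Thus $c(f^*\eta)=c(\eta)$. It follows that $c(\eta)$ depends only on the equivalence class of $\eta$.

Finally, any handle can be moved into $R$ by a diffeomorphism of $(B,P)$. Therefore $c(s\xi)$ is the class of $\xi$, and $c(s\xi')$ is the class of $\xi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Note that $2\kappa\leq5802\,\ell\leq g$. Suppose that two connected covers $\xi,\xi'$ of genus $g$ have the same invariant. By Theorem \ref{stable}(2), we have $s^N\xi\cong s^N\xi'$ for some $N$. Applying Proposition \ref{cancel} $N$ times gives $\xi\cong\xi'$.

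By Theorem \ref{stable}(1), each element of $\mathcal S$ is realized by a connected cover of some genus $g'$. If $g'<g$, we stabilize it. If $g'>g$, we remove $g'-g$ trivial handles by Theorem \ref{main1}. Neither operation affects connectedness or the invariant.
\end{proof}

The bound in Theorem \ref{main2} has the right order of growth. We show this with a determinant invariant of the kind used for Nielsen equivalence of generating sets.

\begin{exam}\label{sharp}
Let $B$ have genus $g\geq2$, and let $N$ be the kernel of a surjection $\chi\colon\pi_1(B)\to\Z/3$. Then $N^{\rm ab}$ has rank $6g-4$, and its $\Z/3$--invariant part has rank $2g$. Let $\omega$ be a primitive cube root of unity. The quotient $W$ of $N^{\rm ab}\otimes_{\Z[\Z/3]}\Z[\omega]$ by its torsion is thus a free $\Z[\omega]$--module of rank $2g-2$.

Reduce $W$ along the map $\Z[\omega]\to\mathbb F_{13}$, $\omega\mapsto3$, to get $V\cong\mathbb F_{13}^{\,2g-2}$. Dividing $\pi_1(B)$ by the kernel of $N\to V$ gives a surjection
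\[
\varphi\colon\pi_1(B)\to G=V\rtimes\Z/3 ,
\]
where the extension splits because the orders are coprime. A generator of $\Z/3$ acts on $\Lambda^2V$ by the scalar $9\neq1$. Hence $H_2(G;\Z)=(\Lambda^2V)_{\Z/3}=0$.

Take $\alpha\in GL(V)$ with determinant $2$. It extends to an automorphism of $G$ which is the identity on $\Z/3$. Suppose that $\varphi$ and $\alpha\varphi$ define equivalent covers. Then $\varphi f=\alpha\varphi$ for some automorphism $f$ of $\pi_1(B)$. Since $\chi f=\chi$, the map $f$ induces a $\Z[\omega]$--linear automorphism of $W$ which reduces to $\alpha$. Its determinant is a unit of $\Z[\omega]$, so $2\in\{\pm1,\pm3,\pm9\}$ in $\mathbb F_{13}$. This is false. Thus the Schur invariant is not injective in genus $g$, although $|G|=3\cdot13^{2g-2}<2^{8g}$.
\end{exam}

Let $g_0(n)$ be the least integer such that the conclusion of Theorem \ref{main2} holds for all groups of order at most $n$ and all $g\geq g_0(n)$. The theorem and the example together give the following.

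\begin{cor}
For $n\geq2^{16}$ we have $\frac18\log_2n<g_0(n)\leq\lceil6000\log_2n\rceil$.
\end{cor}

\section{Applications and problems}

We close with two consequences of Theorem \ref{main1} and some questions which it leaves open.

Livingston \cite{Li2} asked for the least order of a finite group $G$ admitting a homomorphism from the fundamental group of a closed surface of genus $g$ with no essential simple closed curve in its kernel. For $g\geq2$ he gave the upper bound $g^{2g+1}$. A trivial handle contains such curves, so Theorem \ref{main1} gives an exponential lower bound.

\begin{cor}
The least order in Livingston's problem is greater than $2^{g/2900}$.
\end{cor}

Now let $\xi$ be a connected $G$--cover of $(B,P)$ with $B$ closed. Let $\Lambda$ be the group of diffeomorphisms of $\tilde B$ which commute with $G$ and preserve the preimage of $P$. Its action on $H_1(\tilde B;\Z)$ is the {\it Prym representation}. Putman and Wieland \cite{PW} conjectured that every non-zero vector has an infinite orbit. They showed that this is closely tied to Ivanov's question on the abelianizations of finite index subgroups of mapping class groups. Markovi\'c \cite{Ma} found a counterexample in genus two.

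Following work of Grunewald, Larsen, Lubotzky, and Malestein \cite{GLLM}, Looijenga \cite{Lo} proved the conjecture for covers with a trivial handle. He also proved the following theorem: if $\xi$ is trivial over a subsurface of $B-P$ of genus two with connected boundary, then the image of $\Lambda$ has finite index in the centralizer of $G$ in ${\rm Sp}(H_1(\tilde B;\Z))$. By Theorem \ref{main1}, these hypotheses hold automatically in an exponential range.

\begin{cor}\label{prym}
Let $\xi$ be a connected $G$--cover of a closed surface of genus $g$, and suppose that $|G|\leq2^{g/3000}$.
\begin{enumerate}
\item $H_1(\tilde B;\Z)$ is generated by lifts of non-separating simple closed curves in $B-P$ with trivial monodromy.
\item Every non-zero vector of $H_1(\tilde B;\mathbb Q)$ has an infinite $\Lambda$--orbit.
\item The image of $\Lambda$ has finite index in the centralizer of $G$ in ${\rm Sp}(H_1(\tilde B;\Z))$.
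\end{enumerate}
\end{cor}

\begin{proof}
We have $g\geq\kappa+1$. Theorem \ref{main1} gives a trivial handle, and then a second one in its complement. Joining them by a band and applying Looijenga's theorem proves (3). We give direct arguments for the other two parts.

(1) Let $x,y$ be simple closed curves in a trivial handle which meet once. The cover $\xi_x$ is connected. Modulo the lifts of $x$ and $y$, the group $H_1(\tilde B;\Z)$ is identified with $H_1(\tilde B_x;\Z)$.

A lift $\tilde y$ of $y$ determines a path $\beta$ in $\tilde B_x$ between the centers of lifts of $D_1$ and $D_2$. Represent a given class of $H_1(\tilde B_x;\Z)$ by a loop $\gamma$ which is based at the initial point of $\beta$ and misses the preimage of $P$. Apply the first paragraph of the proof of Lemma \ref{slide} to the projection of $\gamma\beta$. We obtain a non-separating simple closed curve with trivial monodromy, one of whose lifts represents $[\gamma]$ modulo the lifts of $x$ and $y$.

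(2) Let $c$ be a simple closed curve with trivial monodromy, and let $c_1,\dots,c_{|G|}$ be its lifts. The product of the Dehn twists along the $c_i$ belongs to $\Lambda$, and its $n$-th power acts by
\[
v\mapsto v+n\sum_i\langle v,c_i\rangle c_i .
\]
If $v$ has a finite orbit, then $\sum_i\langle v,c_i\rangle c_i=0$. Pairing with $v$ gives $\sum_i\langle v,c_i\rangle^2=0$. So $v$ is orthogonal to all the generators in (1), and $v=0$.
\end{proof}

\begin{rem}
Landesman and Litt prove (2) when every irreducible representation of $G$ has dimension less than $g$ \cite{LL1}. They determine the identity component of the Zariski closure of the image of $\Lambda$ under a condition of the same kind \cite{LL2}. Their conditions are weaker than ours for groups whose irreducible representations are all small. For the symmetric group on $d$ letters, however, they require a genus superexponential in $d$, while $g\geq3000\,d\log_2d$ suffices in Corollary \ref{prym}.
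\end{rem}

We have not tried to optimize the constants. Lemma \ref{generate} remains true with $\ell$ replaced by the maximal length of a chain of subgroups of $G$, but Proposition \ref{half} uses the order of $G$.

\begin{prob}
Can $\log_2|G|$ be replaced in Theorem \ref{main1} by the maximal length of a chain of subgroups?
\end{prob}

The Conway--Parker theorem (see Fried and V\"olklein \cite{FV}) is the analogue of Theorem \ref{main2} for covers of the sphere with many branch points. Our argument does not apply there, because a loop around two branch points is not equivalent to a loop around one.

\begin{prob}
Does the Conway--Parker theorem hold as soon as each conjugacy class occurs $(\log|G|)^{O(1)}$ times?
\end{prob}

Finally, Theorem \ref{main2} concerns only the connected components of the moduli spaces of $G$--covers.

\begin{prob}
Determine the stable ranges for the higher homology groups studied by Putman \cite{Pu2}.
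\end{prob}

\end{document}
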